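\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}
\def\isom{\simeq}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\title{K3 surfaces of genus 24 and Segre threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28, 14E08, 14J60, 14M15.}

\begin{document}

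\begin{abstract}
We show that a general polarized K3 surface of genus $24$ is equivalent to a general $4$-dimensional space of primitive $3$-forms on a symplectic vector space of dimension $6$. It follows that the moduli space of these surfaces is stably rational, and birational to the moduli space of K3 surfaces of genus $9$.
\end{abstract}

\maketitle

\section{Introduction}

Complex K3 surfaces with a primitive polarization of degree $2g-2$ have an irreducible moduli space $\cF_g$ of dimension $19$. It is of general type for $g\ge 63$ (\cite{ghs}), so its general point can be described by free parameters only for finitely many $g$. The following results are known in this direction.
\begin{enumerate}
\item Mukai proved that $\cF_g$ is unirational for $g\le 13$ and for $g=16$, $18$, $20$ (\cite{mu10,mu18,mu11,mu13,mu16}), in most cases by exhibiting the surface as the zero locus of a section of a vector bundle.
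\item Special cubic fourfolds give the unirationality of $\cF_{14}$ (Nuer \cite{nuer}; see also \cite{fv14}) and of $\cF_{22}$ (Farkas and Verra \cite{fv22}).
\item Meng recently added $g=15$ and $g=21$, using moduli spaces of Kronecker modules (\cite{meng21,meng}).
\end{enumerate}
We know of no published parametrization for $g>22$. Rationality and stable rationality ask for more, since one must also control the fibers of the parametrization. This can be done for some of Mukai's models; for instance, $\cF_{12}$ is rational (\cite{klpz}, Theorem 1.3).

In this paper, we determine the stable birational type of $\cF_{24}$. Let $V$ be a vector space of dimension $6$ with a symplectic form $\omega$, and let
$$V_{14}=\{p\in \textstyle\bigwedge^3V^*\mid p\wedge\omega=0\}$$
be the space of primitive $3$-forms. An isomorphism $\C^2\otimes\C^3\isom V$ defines a {\em Segre threefold} $\P^1\times\P^2\subset\P(V)$, with its {\em lines} $\P^1\times\{b\}$ and its {\em planes} $\{a\}\times \P^2$. For $[P]\in G(4,V_{14})$, let $Z_P$ be the variety of Segre threefolds whose lines are isotropic for $\omega$ and on whose planes all forms in $P$ vanish.

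\begin{theo}\label{th1}
For $P$ general, $Z_P$ is an irreducible surface, birational to a K3 surface of genus $24$. This defines a birational map
$$G(4,V_{14})/\PSp(V)\dashrightarrow \cF_{24}.$$
\end{theo}

The space $P$ also cuts out a K3 surface of genus $9$ on the Lagrangian Grassmannian of $V$. Mukai showed that this identifies the same quotient birationally with $\cF_9$ (\cite{mu10}, Theorem 0.2 and Corollary 0.3), which gives the first half of our second result.

\begin{theo}\label{th2}
The moduli space $\cF_{24}$ is birational to $\cF_9$, and it is stably rational. More precisely, $\cF_{24}\times\P^{32}$ is rational.
\end{theo}

The proof starts from the K3 surface. Following Mukai's method, we use rigid bundles $A$ and $B$ of ranks $2$ and $3$, and take $V^*=\Hom(B,A)$. The closest earlier work is \cite{meng}, where Meng shows that this space has dimension $6$ and embeds the surface in a moduli space of Kronecker modules (Series A with $m=6$ there); he describes the image for $m\le5$. We construct $\omega$ in section \ref{s2} and $P$ in section \ref{s3}. In section \ref{s4}, we show that they determine the surface. Theorem \ref{th1} then follows from a dimension count.

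\medskip

\noindent{\bf Notation.} We work over $\C$, and Grassmannians and projective bundles parametrize subspaces. In sections \ref{s2} to \ref{s4}, $S$ is a K3 surface with $\Pic(S)=\Z L$, where $L=\cO_S(1)$ is ample and $L^2=46$. A sheaf $F$ of rank $r$, with $c_1(F)=dL$ and $\chi(F)=r+s$, has degree $d$, slope $\mu(F)=d/r$, and Mukai vector $v(F)=(r,d,s)$. Thus
$$\chi(F,F')=rs'+r's-46dd'\quad{\rm and}\quad v(F)^2=46d^2-2rs.$$
Stability means slope stability. A stable sheaf satisfies $v(F)^2\ge-2$, and tensor products of semistable bundles are semistable (\cite{hl}, Theorem 3.1.4).

\section{The symplectic form}\label{s2}

There are stable vector bundles $A$ and $B$ on $S$, unique up to isomorphism, with
$$v(A)=(2,1,12)\quad{\rm and}\quad v(B)=(3,1,8)$$
(\cite{huy}, Chapter 10; \cite{meng}, Proposition 2.1). Set $V=\Hom(B,A)^*$ and let
$$M:A^*\otimes B\to V\otimes\cO_S$$
be the transpose of the evaluation map. We write $ab$ for $M(a\otimes b)$.

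\begin{prop}\label{omega}
1) The space $V$ has dimension $6$, the morphism $M$ is injective, and $\det(M)$ defines an integral curve $\Gamma\in|L|$. For every $x\in S$ and every nonzero $a\in A_x^*$, the map $M_x$ is injective on $a\otimes B_x$.

2) Up to a scalar, there is a unique nonzero $\omega\in\bigwedge^2V^*$ such that $\omega(ab,a'b)=0$ for all $x\in S$, $a,a'\in A_x^*$, and $b\in B_x$. It is nondegenerate.
\end{prop}

Call a pair $(F,G)$ of stable sheaves {\em adjacent} if $F$ is locally free and
$$\rk(F)\deg(G)-\rk(G)\deg(F)=1.$$
Our main tool is the following lemma of Yoshioka (\cite{yos}, Lemma 2.1), whose short proof we include.

\begin{lemm}\label{adj}
Let $(F,G)$ be an adjacent pair.

1) If $0\to F\to E\to G\to0$ does not split, $E$ is stable. In particular, if $(v(F)+v(G))^2<-2$, then $\Ext^1(G,F)=\Ext^1(F,G)=0$ and $\dim\Hom(F,G)=\chi(F,G)$.

2) Assume that $G$ is locally free and let $U\subset\Hom(F,G)$ be a subspace. If $U\otimes F\to G$ is not injective, its cokernel has finite length $\ell$ and its kernel is a stable bundle with Mukai vector
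$$\dim(U)v(F)-v(G)+(0,0,\ell).$$
\end{lemm}

\begin{proof}
A rational number strictly between $\mu(F)$ and $\mu(G)$ has denominator at least $\rk(F)+\rk(G)$.

1) If $E$ is not stable, it therefore has a stable subsheaf $E'$ of slope $\ge\mu(G)$. Then $E'$ injects into $G$ with a quotient of finite length. Since $\Ext^1(G/E',F)=0$, the extension splits. The rest follows from Serre duality and from $\Hom(G,F)=0$.

2) The kernel $K$ is locally free and $\Hom(F,K)=0$. A stable subsheaf of $U\otimes F$ of slope $\mu(F)$ has double dual $F$, so all nonzero subsheaves of $K$ have slope $<\mu(F)$. The image thus has slope $>\mu(F)$ and rank $\le\rk(G)$. Hence its slope is $\mu(G)$, and it has finite colength in $G$. We now have $\rk(K)\deg(F)-\rk(F)\deg(K)=1$, so no subsheaf of $K$ of smaller rank has its slope in $[\mu(K),\mu(F))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{omega}]
1) We argue as in \cite{meng}. By Lemma \ref{adj}.1), $\dim V=\chi(B,A)=6$ and $\Ext^1(A,B)=0$. The bundle $B^*\otimes A$ is semistable of rank $6$ and degree $1$, hence stable. Lemma \ref{adj}.2) for the pair $(\cO_S,B^*\otimes A)$ shows that $M$ is generically an isomorphism. All curves in $|L|$ are integral.

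Let $A'$ be the kernel of $a:A\to\C_x$. The pair $(B,A')$ is adjacent and $(v(B)+v(A'))^2=-6$. Hence $\Ext^1(B,A')=0$, and $a$ induces a surjection $V^*\to B_x^*$.

\medskip

2) The bundle $B'=B^*(1)$ has Mukai vector $(3,2,31)$. Since $A^*(1)\isom A$, we have $\dim\Hom(A,B')=6$ and $\Ext^1(B',A)=0$. By Lemma \ref{adj}.2), the kernel $K$ of $A^{\oplus6}\to B'$ is stable of slope $4/9$. Dualizing and twisting gives an exact sequence
$$0\to B\to A^{\oplus 6}\to K^*(1).$$
As $\mu(K^*(1))=5/9<\mu(B')$, we get $\Ext^1(B',B)=0$, so that $\Hom(B,B')$ has dimension $\chi(B,B')=25$. Now
$$\Hom(B,B')=H^0(S,\Sym^2B^*(1))\oplus H^0(S,B)$$
and $h^0(S,B)=11$, hence $h^0(S,\Sym^2B^*(1))=14$. The forms $\omega$ we are looking for make up the kernel of the map
$$\textstyle\bigwedge^2V^*\to H^0(S,\bigwedge^2A\otimes\Sym^2B^*)$$
induced by $M$. Its source has dimension $15$, so this kernel is nonzero.

Let $\omega$ be any nonzero element of the kernel. Denoting by brackets the exterior product $\bigwedge^3B\to L$, we can write
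\begin{equation}\label{beta}
\omega(ab,a'b')=[\beta(aa'),b,b']
\end{equation}
for a nonzero morphism $\beta:\Sym^2A^*\to B(-1)$. The bundle $\Sym^2A^*(1)$ of traceless endomorphisms of $A$ is semistable, self-dual, of rank $3$, and has no sections, so it is stable. If the image of $\beta$ had rank $1$ or $2$, its slope would lie strictly between $-1$ and $-2/3$, which is impossible. Thus $\beta$ is generically invertible.

At a general point of $S$, choose a basis $(a,e)$ of $A_x^*$ and set
\begin{equation}\label{bj}
b_0=\beta(a^2),\quad b_1=\beta(ae),\quad b_2=\beta(e^2).
\end{equation}
If $ab+eb'$ is in the kernel of $\omega$, then
$$b_0\wedge b+b_1\wedge b'=b_1\wedge b+b_2\wedge b'=0.$$
Hence $b$ and $b'$ lie in $\langle b_0,b_1\rangle\cap\langle b_1,b_2\rangle=\langle b_1\rangle$, and then they vanish. So every nonzero $\omega$ in the kernel is nondegenerate. Since any pencil of $2$-forms contains a degenerate form, the kernel is a line.
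\end{proof}

\begin{rema}\label{homog}
The Pfaffian of the form (\ref{beta}) on $\C^2\otimes\C^3$ is a cubic polynomial in $\beta$ which is invariant under $\SL_3$. It is therefore a multiple of $\det(\beta)$, and we just saw that it is not zero. A Segre threefold with isotropic lines thus corresponds to an isomorphism $\beta:\Sym^2\C^2\to\C^3$. These threefolds consequently form a single orbit of $\PSp(V)$, with stabilizer $\PGL_2$, of dimension $18$. Each $x\notin\Gamma$ defines one of them.
\end{rema}

\section{The space of $3$-forms}\label{s3}

Restriction to the subspaces $M(a\otimes B_x)$ defines a morphism
$$\rho:V_{14}\otimes\cO_S\to\Sym^3A\otimes\det B^*=\Sym^3A(-1).$$
Let $P\subset V_{14}$ be the kernel of the induced map on global sections, and let $R\subset P\otimes V^*$ be the kernel of
$$P\otimes V^*\to\textstyle\bigwedge^2V^*,\qquad p\otimes\omega(v,\cdot)\mapsto p(v,\cdot,\cdot).$$
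The space $R$ depends only on $(V,\omega,P)$. Recall that $V_{14}$ is the annihilator of $\omega^{-1}\wedge V\subset\bigwedge^3V$, where $\omega^{-1}\in\bigwedge^2V$ is the dual bivector. The forms $p(v,\cdot,\cdot)$ therefore vanish on $\omega^{-1}$, and
\begin{equation}\label{quatorze}
\dim\bigl((P\otimes V^*)/R\bigr)\le14.
\end{equation}

\begin{theo}\label{forms}
The space $P$ has dimension $4$. There are a stable bundle $C$ with $v(C)=(4,1,6)$ and an isomorphism $P\isom\Hom(C,B)$ such that the composition map
$$P\otimes V^*=\Hom(C,B)\otimes\Hom(B,A)\to\Hom(C,A)$$
vanishes on $R$.
\end{theo}

We define $C\subset\Sym^3A(-1)$ as the double dual of the image of $\rho$. To understand it, we study the morphism
$$\Theta:\Sym^3A^*(1)\oplus(V\otimes\cO_S)\to\textstyle\bigwedge^3V\otimes\cO_S,\qquad(\tau,v)\mapsto(\bigwedge^3M)(\tau)+\omega^{-1}\wedge v,$$
whose cokernel is that of the transpose of $\rho$.

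We first choose coordinates over the local ring of $S$ at the generic point of $\Gamma$, with uniformizer $\eps$. By Proposition \ref{omega}.1), $\det(M)$ vanishes to order $1$, and the kernel of $M$ modulo $\eps$ is spanned by a tensor of rank $2$. There are therefore bases $(a,e)$ of $A^*$ and $(c_0,c_1,c_2)$ of $B$ such that
$$z_0=ac_0,\quad z_1=ac_1,\quad z_2=ec_1,\quad w_0=ac_2,\quad w_1=ec_2,\quad n=(ec_0-ac_1)/\eps$$
form a basis of $V$ over that ring. Let $H$ be the span of the $z_i$ and the $w_j$. Modulo $\eps$, it is the image of $M$, and the conditions $\omega(ab,eb)=0$ read
\begin{equation}\label{hankel}
\omega(z_i,z_j)=0,\quad\omega(w_0,w_1)=0,\quad\omega(z_i,w_j)=m_{i+j}
\end{equation}
for some $m_0,\dots,m_3$. The $3\times2$ matrix $(m_{i+j})$ has rank $2$, because $\omega\vert_H$ has rank $4$. The trivector of the plane $M((a+te)\otimes B)$ is
\begin{equation}\label{tau}
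\sum_{i=0}^3t^i\tau_i=(z_0+tz_1+t\eps n)\wedge(z_1+tz_2)\wedge(w_0+tw_1).
\end{equation}
The $\tau_i$ are the images of a basis of $\Sym^3A^*(1)$, with which we identify them. They are independent modulo $\eps$.

\begin{lemm}\label{local}
At the generic point of $\Gamma$, the kernel of $\Theta$ modulo $\eps$ is spanned by a pair $(\tau,v)$, where $v$ spans $H^\perp$ and
$$\tau=m_0\tau_3-m_1\tau_2+m_2\tau_1-m_3\tau_0,$$
and the torsion of the cokernel of $\Theta$ has length $1$. Outside $\Gamma$, the map $\Theta$ is injective on every fiber.
\end{lemm}

\begin{proof}
Write $\omega^{-1}=n\wedge h+\theta$, with $h\in H$ and $\theta\in\bigwedge^2H$. Then $h$ spans $H^\perp$, and $\theta$ induces on $H/h$ the bivector dual to $\omega$. For $v=v_0+\lambda n$ with $v_0\in H$, we have
\begin{equation}\label{wedge}
\omega^{-1}\wedge v=n\wedge(h\wedge v_0+\lambda\theta)+\theta\wedge v_0.
\end{equation}
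Modulo $\eps$, this lies in $\bigwedge^3H$ only when $v$ is proportional to $h$, so the kernel has dimension at most $1$. On the other hand, by (\ref{hankel}), any $3$-form $p$ satisfies
$$(\omega\wedge p)(z_0,z_1,z_2,w_0,w_1)\equiv p(\tau)\pmod\eps.$$
Hence $\tau$ is annihilated by $V_{14}$ modulo $\eps$, which gives the first assertion.

Assume that this element of the kernel lifts to the kernel modulo $\eps^2$. By (\ref{tau}), the part of $\tau$ that involves $n$ is $\eps n\wedge\xi$, where
$$\xi=u_0\wedge w_0+u_1\wedge w_1,\qquad u_0=m_2z_1-m_1z_2,\quad u_1=m_0z_2-m_1z_1.$$
By (\ref{wedge}), $\xi$ is a multiple of $\theta$ modulo $\eps$ and $h$. This means that
$$\bigl(\omega(u_i,w_j)\bigr)=\begin{pmatrix}0&m_2^2-m_1m_3\\ m_0m_2-m_1^2&m_0m_3-m_1m_2\end{pmatrix}$$
is a scalar matrix. All maximal minors of $(m_{i+j})$ then vanish, a contradiction.

It follows that $\Theta$ is generically injective and that the torsion has length $1$. By Remark \ref{homog}, the rank of $\Theta$ is constant outside $\Gamma$.
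\end{proof}

\begin{lemm}\label{stableC}
The bundle $C$ is stable, of rank $4$ and degree $1$, and $\dim P\ge4$.
\end{lemm}

\begin{proof}
The rank and the degree are given by Lemma \ref{local}, since $\Sym^3A(-1)$ has degree $2$.

Let us prove $\Hom(C,\cO_S)=0$. A morphism $C\to\cO_S$ is given by a linear form on $V_{14}$ that vanishes on the kernel of $\rho$. This form is represented by a constant trivector $\Theta(\tau,v)$, where $\tau$ and $v$ are rational sections. By Lemma \ref{local}, the pair $(\tau,v)$ is regular outside $\Gamma$ and has at most a simple pole along $\Gamma$, with residue in the kernel described there. In particular, the residue of $v$ is orthogonal to the image of $M$.

The section $\omega(v,\cdot)\circ M$ of $A\otimes B^*$ is thus regular. All sections of this bundle come from $V^*$, so $v$ is constant. The residue is then zero, and $\tau$ is a regular section of $\Sym^3A^*(1)$. This bundle is semistable of negative slope, so $\tau=0$, and our linear form is zero.

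Since $C$ is generated by its sections outside a finite set, a torsion-free quotient of $C$ has nonnegative degree, and its double dual is trivial if the degree is $0$. All nonzero torsion-free quotients therefore have positive degree, and $C$ is stable.

Write $v(C)=(4,1,s)$. Stability gives $s\le6$. If $C$ had $11$ independent sections, Lemma \ref{adj}.2) for $(\cO_S,C)$ would produce a stable bundle with Mukai vector $(7,-1,11-s+\ell)$, of square at most $46-70$. Hence $h^0(S,C)\le10$ and $\dim P\ge14-10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
We attach to each $p\in P$ a morphism $C\to B$. We compute with a local basis $(a,e)$ of $A^*$, which also trivializes $L$.

\medskip

\noindent{\em Step 1: a morphism $\Sym^3A(-1)\to B(1)$.} Define endomorphisms $X$ and $X'$ of $B$ by
$$p(ab,ab',eb'')=[b,b',Xb''],\qquad p(eb,eb',ab'')=-[b,b',X'b''].$$
The restriction of $p$ to $M((a+te)\otimes B)$ is $t\tr(X)-t^2\tr(X')$, so both traces vanish. In other words,
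\begin{equation}\label{trace}
[Xb,b',b'']+[b,Xb',b'']+[b,b',Xb'']=0,
\end{equation}
and likewise for $X'$. It follows that replacing $a$ by $a+te$ replaces $X$ by $X+tX'$. Thus $X$ and $X'$ are the values at $a$ and $e$ of a globally defined morphism $X(\cdot):A^*\to \mathcal{E}nd(B)$.

With the notation (\ref{bj}), and for a basis $(c_0,c_1,c_2)$ of $B$ of volume $1$, we have
\begin{align*}
(\omega\wedge p)(ac_0,ac_1,ac_2,eb,eb')&=-[b,b',X'b_0]-[b_1,b,Xb']-[b_1,Xb,b']\\
&=[Xb_1-X'b_0,b,b'].
\end{align*}
Since $p$ is primitive, $Xb_1=X'b_0$. Exchanging the roles of $a$ and $e$ gives $Xb_2=X'b_1$. The expression $X(a_1)\beta(a_2a_3)$ is therefore symmetric in $a_1,a_2,a_3$. It defines a morphism $Y_p:\Sym^3A^*\to B(-1)$, whose values $Y_i=Y_p(a^{3-i}e^i)$ satisfy
\begin{equation}\label{Y}
Y_j=Xb_j,\qquad Y_{j+1}=X'b_j\qquad(j=0,1,2).
\end{equation}
As $\beta$ and $M$ are generically invertible, $Y_p$ determines $p$. Using $A^*\isom A(-1)$, we view it as a morphism $\Sym^3A(-1)\to B(1)$.

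\medskip

\noindent{\em Step 2: division by $\det(M)$.} We use the coordinates of Lemma \ref{local}, modulo $\eps$. The image of $\rho$ is the hyperplane annihilated by $\tau$. Under the identification of $\Sym^3A$ with $\Sym^3A^*$, it is the kernel of the linear form $a^{3-i}e^i\mapsto m_i$.

By (\ref{beta}) and (\ref{hankel}), we have $b_j=m_{j+1}c_0-m_jc_1$. The relation $ac_1=ec_0$ can be written $(a+te)c_1=e(c_0+tc_1)$. Since $p$ vanishes on $M((a+te)\otimes B)$, it implies $(X+tX')(c_0+tc_1)=0$ for all $t$, that is,
$$Xc_0=X'c_1=0\quad{\rm and}\quad X'c_0=-Xc_1.$$
Now (\ref{Y}) gives $Y_i=m_iX'c_0$ for $0\le i\le 3$. Hence $Y_p\vert_C$ vanishes along $\Gamma$, and
$$\varphi_p=Y_p/\det(M)$$
is a morphism $C\to B$. The map $p\mapsto\varphi_p$ is linear and injective.

By Lemma \ref{stableC}, we can apply Lemma \ref{adj}.2) to the pair $(B^*,C^*)$ and a $4$-dimensional space of morphisms. We obtain a stable bundle with Mukai vector $(8,-3,32-s+\ell)$. The inequality
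$$414-16(32-s+\ell)\ge-2,$$
together with $s\le 6$, forces $s=6$ and $\ell=0$. By Lemma \ref{adj}.1), $\Hom(C,B)$ has dimension $\chi(C,B)=4$. Thus $P\isom\Hom(C,B)$. We also record that, since $\ell=0$,
\begin{equation}\label{onto}
P\otimes B^*\to C^*\quad\hbox{is surjective.}
\end{equation}

\medskip

\noindent{\em Step 3: the relations.} We work at a point outside $\Gamma$. Represent a linear form $f$ on $V$ by the pair $(\lambda,\lambda')$ of elements of $\bigwedge^2B$ such that $f(ab)=b\wedge\lambda$ and $f(eb)=b\wedge\lambda'$. By (\ref{beta}) and (\ref{trace}),
\begin{align*}
\omega(\cdot,aY_0)&=(Y_0\wedge b_0,\ Y_0\wedge b_1),\\
\omega(\cdot,eY_0)&=(Y_0\wedge b_1,\ Y_0\wedge b_2),\\
p(\cdot,ac,ac')&=(0,\ -Xc\wedge c'-c\wedge Xc'),\\
p(\cdot,ac,ec')&=(c\wedge Xc',\ -X'c\wedge c').
\end{align*}
Substituting (\ref{Y}), we find, for all $v\in V$,
\begin{align*}
-\omega(v,aY_p(a^3))&=p(v,ab_0,eb_0)+p(v,ab_0,ab_1),\\
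-\omega(v,eY_p(a^3))&=p(v,ab_1,eb_0)+p(v,ab_0,ab_2).
\end{align*}
The right-hand sides are linear functions of the $2$-form $p(v,\cdot,\cdot)$ alone. If $\sum p_i\otimes\omega(v_i,\cdot)$ lies in $R$, the morphism $\sum\omega(v_i,\cdot)\circ\varphi_{p_i}$ therefore kills $a^3$. Cubes span $\Sym^3A_x^*$, so this morphism is zero.
\end{proof}

\section{Recovering the surface}\label{s4}

\begin{theo}\label{torelli}
Let $S$ and $S'$ be K3 surfaces of genus $24$ and Picard number $1$, with associated data $(V,\omega,P)$ and $(V',\omega',P')$. Assume that an isomorphism $\gamma:V'\to V$ identifies $\C\omega'$ with $\C\omega$ and $P'$ with $P$. Then $S\isom S'$. If $S=S'$, the map $\gamma$ is a scalar.
\end{theo}

We will recover the threefold $\Pi=\P(A^*)$ together with its morphism
$$\iota:\Pi\to G(3,V),\qquad (x,[a])\mapsto M(a\otimes B_x).$$

\begin{lemm}\label{three}
Let $E\subset V^*$ be a subspace of dimension $3$ and let $K$ be the kernel of $f_E:E\otimes B\to A$.

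1) The cokernel of $f_E$ has length $\ell\le1$, with equality if and only if $E^\perp\in\iota(\Pi)$. The morphism $\iota$ is injective.

2) We have $\dim\Hom(C,K)\le2$. In case of equality, the evaluation map $C^{\oplus2}\to K$ has kernel $\cO_S$ and a cokernel of length $\ell+1$.
\end{lemm}

\begin{proof}
1) By Lemma \ref{adj}.2), $\ell$ is finite and $K$ is stable with $v(K)=(7,2,12+\ell)$. The square of this vector is $16-14\ell$, so $\ell\le1$. A quotient $a:A\to\C_x$ kills the image of $f_E$ exactly when $E^\perp=\iota(x,[a])$. It is then the cokernel of $f_E$, so $E$ determines $(x,[a])$.

2) The pair $(C,K)$ is adjacent. For a subspace of $\Hom(C,K)$ of dimension $k\ge2$, the evaluation map therefore has a cokernel of finite length $j$ and a stable kernel with Mukai vector
$$(4k-7,\ k-2,\ 6k-12-\ell+j).$$
For $k=3$, its square is at most $46-50$, which is impossible. For $k=2$, the kernel is a line bundle of degree $0$. It is thus $\cO_S$, whose Mukai vector is $(1,0,1)$, and $j=\ell+1$.
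\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
We identify $V'$ with $V$ by $\gamma$, and mark with a prime the objects attached to $S'$. The space $R$ is the same for both surfaces. Let $\cO(-\zeta)\subset A'^*$ be the tautological line bundle on $\Pi'$, and let $\cE_3\subset V^*\otimes\cO_{\Pi'}$ be the annihilator of the subbundle $B'(-\zeta)\subset V\otimes\cO_{\Pi'}$. We have
$$c_1(\cE_3)=L'-3\zeta.$$

Set $Q=(P\otimes V^*)/R$. By Theorem \ref{forms} for $S'$, there is a complex
\begin{equation}\label{onPi}
P\otimes\cE_3\to Q\otimes\cO_{\Pi'}\to C'^*(\zeta),
\end{equation}
where the second map is induced by $Q\to\Hom(C',A')$ and $A'\to\cO(\zeta)$. This second map is surjective, by Proposition \ref{omega}.1) and (\ref{onto}). By (\ref{quatorze}), the first map has rank at most $10$ at every point.

At a point where $\cE_3$ has fiber $E$, the kernel of the first map is $R\cap(P\otimes E)$, which thus has dimension at least $2$. By Theorem \ref{forms} for $S$, it is contained in $\Hom(C,\ker f_E)$. Lemma \ref{three}.2) shows that these two spaces are equal, of dimension $2$. Hence (\ref{onPi}) is exact, and the kernel of its first map is a subbundle $\cE_2$ of rank $2$, with
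$$c_1(\cE_2)=4(L'-3\zeta)+(4\zeta-L')=3L'-8\zeta.$$

We now have a complex of vector bundles on $S\times\Pi'$:
\begin{equation}\label{complex}
C\boxtimes\cE_2\to B\boxtimes\cE_3\to A\boxtimes\cO_{\Pi'}.
\end{equation}
Lemma \ref{three} describes its restriction to each slice $S\times\{\pi\}$. In particular, the two maps have ranks $7$ and $2$ outside a closed subset which is finite over $\Pi'$.

Assume $\iota'(\Pi')\not\subset\iota(\Pi)$. On a general slice, the second map is then surjective, and the middle cohomology has length $1$. So the cokernel of (\ref{complex}) is supported in dimension at most $2$. The support of its middle cohomology has a single component of dimension $3$, with multiplicity $1$. This component is finite and birational over the smooth variety $\Pi'$, hence is the graph of a morphism
$$y:\Pi'\to S.$$
Finally, the kernel of the first map is reflexive of rank $1$ and trivial on a general slice, so it is a line bundle pulled back from $\Pi'$.

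We compute the second Chern character of (\ref{complex}) in two ways. Since $A$, $B$, and $C$ all have first Chern class $L$, the K\"unneth component in $H^2(S,\Q)\otimes H^2(\Pi',\Q)$ of the class of the graph of $y$ is $L\otimes D$, where
$$D=c_1(\cE_3)-c_1(\cE_2)=5\zeta-2L'.$$
Thus $y^*\alpha=(\alpha\cdot L)D$ for all $\alpha\in H^2(S,\Q)$. Taking $\alpha$ orthogonal to $L$ with $\alpha^2\ne0$, we see that $y^*$ vanishes on $H^4(S,\Q)$. Taking $\alpha=L$, we then get $D^2=0$. However, $\zeta^2L'=\zeta L'^2=46$, so that
$$D^2L'=(25-20)\cdot46\ne0.$$

This contradiction proves $\iota'(\Pi')=\iota(\Pi)$. As $\iota$ and $\iota'$ are injective, $\Pi$ and $\Pi'$ are both the normalization of this threefold. K3 surfaces are not uniruled, so the resulting isomorphism $\Pi'\isom\Pi$ respects the rulings and induces an isomorphism $S'\isom S$.

If $S=S'$, this isomorphism is the identity, because $S$ has no other automorphism (\cite{huy}, Corollary 15.2.12). Since $A$ is simple and $\Pic(S)$ is torsion-free, the automorphism of $\Pi$ is the identity as well. Thus $\gamma$ preserves the subbundle $B(-\zeta)\subset V\otimes\cO_\Pi$. This bundle is simple and its fibers span $V$, so $\gamma$ is a scalar.
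\end{proof}

\section{The birational type of $\cF_{24}$}\label{s5}

We now fix the symplectic space $(V,\omega)$ and set $G=\PSp(V)$, a group of dimension $21$.

\begin{proof}[Proof of Theorem \ref{th1}]
Choose an irreducible variety $T$, dominant and generically finite over $\cF_{24}$, which carries a family of K3 surfaces together with the bundles $A$ and $B$. The symplectic form and the space $P$ were defined as kernels of linear maps. After shrinking $T$, they therefore vary algebraically and keep the ranks they have at a very general point. Let $\widetilde T\to T$ be the $G$-torsor of identifications, up to scalars, of these symplectic spaces with $V$. We get a $G$-equivariant morphism
$$\widetilde T\to G(4,V_{14})$$
between irreducible varieties of dimension $40$.

By Theorem \ref{torelli}, it is generically finite, hence dominant, and $G$ acts generically freely on $G(4,V_{14})$. The same theorem shows that two very general points of $T$ have the same image in $G(4,V_{14})/G$ if and only if they have the same image in $\cF_{24}$. These two varieties are thus birational.

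It remains to identify the surface attached to a general $P$. By Remark \ref{homog} and Lemma \ref{local}, the Segre threefolds with isotropic lines form an irreducible variety of dimension $18$, and each of them imposes $4$ linear conditions on $V_{14}$. The variety $I$ of pairs $(P,\Sigma)$ with $\Sigma\in Z_P$ is therefore irreducible, of dimension $18+\dim G(4,10)=42$.

For the surface $S$ attached to $P$, the map $S\smallsetminus\Gamma\to Z_P$ is injective by Lemma \ref{three}.1). As $P$ varies, its images fill a constructible subset of $I$ of dimension $42$. The complement of this subset meets a general fiber $Z_P$, which has pure dimension $2$, in dimension at most $1$. Hence $Z_P$ is irreducible and birational to $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Only the rationality of $\cF_{24}\times\P^{32}$ remains to be proved. We use the standard method of fibering one quotient in two ways; related arguments are applied to moduli of curves in \cite{curves}.

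Let $\Delta$ be a quaternion algebra, possibly split, over a field $k$. The form of $G(2j,2n)$ associated with the algebra $M_n(\Delta)$ is the Grassmannian of $\Delta$-submodules of rank $j$ in $\Delta^n$ (\cite{kmrt}, \S1.C). It is $k$-rational, since graphs of linear maps $\Delta^j\to\Delta^{n-j}$ form a dense open subset.

Consider the quotient
$$N=\bigl(G(4,V_{14})\times G(2,V^{\oplus3})\bigr)/G.$$
Since $G$ acts generically freely on $G(4,V_{14})$, the algebra $\End(V)$ descends to a central simple algebra of degree $6$ over $\C(\cF_{24})$. It has a symplectic involution, so its period divides $2$. Its index divides $6$ and has the same prime factors as the period, hence divides $2$. The generic fiber of $N\dashrightarrow\cF_{24}$ is therefore a form of $G(2,18)$ of the above type, and $N$ is birational to $\cF_{24}\times\P^{32}$.

On the other hand, a general point of $G(2,V^{\oplus3})$ is an isomorphism $\C^2\otimes\C^3\to V$, given up to $\GL_2$. Hence $N$ is birational to the quotient by $\PGL_2$ of the variety of pairs $([\omega],P)$, where $\omega$ is a symplectic form on $\C^2\otimes\C^3$ and $P$ is a $4$-dimensional space of primitive $3$-forms. The class $[\omega]$ varies in
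$$\P\bigl(\textstyle\bigwedge^2(\C^2\otimes\C^3)^*\bigr)=\P(\mathfrak{sl}_2^{\oplus3}\oplus\C^6).$$
The group $\PGL_2$ acts generically freely on $\mathfrak{sl}_2^{\oplus2}$, with quotient $\C^3$. It thus acts generically freely on this projective space, and the quotient, being birationally a vector bundle over $\C^3$, is rational.

The center of $\GL_2$ acts with odd weight on $3$-forms. Over the function field of this last quotient, the endomorphisms of the space of primitive $3$-forms therefore descend to $M_7(\Delta)$, where $\Delta$ is the quaternion algebra of the generic $\PGL_2$-torsor. The corresponding form of $G(4,14)$ is rational, hence so is $N$.
\end{proof}

\section{Further comments and questions}

We do not know whether $\cF_{24}$ is rational. By Theorem \ref{th2}, this is equivalent to the rationality of $\cF_9$.

The birational map between these two spaces is not induced by an isogeny of K3 surfaces. For $P$ very general, the two transcendental lattices have discriminants $16$ and $46$ up to sign, so they are not isometric over $\Q$. It would be interesting to know which Noether--Lefschetz divisors this map contracts, and what becomes of the divisor of nodal surfaces on each side.

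\end{document}
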